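\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}

\title{Ricci solitons on all spheres of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every sphere of sufficiently large dimension carries a shrinking Ricci soliton which is not Einstein, and that the number of such solitons, up to homothety, tends to infinity with the dimension. The solitons have cohomogeneity one. Near one singular orbit they are modelled on noncompact solitons of dimension between six and nine. They close up at the other by following the Ricci flow of a homogeneous sphere with two isotropy summands.
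\end{abstract}

\maketitle

\section{Introduction}
A Riemannian metric $g$ on a closed manifold is a \emph{shrinking Ricci soliton} if, after rescaling,
\begin{equation}\label{eq:soliton}
\Ric(g)+\Hess F=g
\end{equation}
for some smooth function $F$. Under the Ricci flow, such a metric changes only by diffeomorphisms and scaling, so it is a model for a finite time singularity. It is Einstein exactly when $F$ is constant.

The classical non-Einstein examples are K\"ahler \cite{Koiso,Cao,WZ}. Recently, Buttsworth and Wood \cite{BW} answered a question of Tian and Cao: starting from a numerical solution, they constructed a compact non-Einstein soliton which is locally irreducible and nowhere locally K\"ahler. It is natural to ask which spheres carry a non-Einstein soliton, and here the published results known to us are all negative. There is none in dimensions two and three \cite{Hamilton,Ivey}, none with rotational symmetry \cite{Kotschwar}, and none of cohomogeneity one on $S^4$ \cite{S4}. The numerical search of Dancer, Hall and Wang \cite{DHW}, on spaces carrying B\"ohm's Einstein metrics, did not find any either.

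In this paper, we settle the question in all but finitely many dimensions. We will prove (theorem \ref{thm:main}) that \emph{for every $k$ there exists $n_0$ such that every standard sphere $S^n$ with $n\geq n_0$ carries at least $k$ pairwise non-homothetic shrinking Ricci solitons which are not Einstein}. The proof does not use a computer.

Our starting point is Buzano's description \cite{Buzano} of the Ricci flow on homogeneous spaces with two isotropy summands. There, the ratio of the two metric coefficients is monotone. If it starts between two Einstein values, the space shrinks to a point and becomes asymptotically Einstein. For the Hopf fibration $S^3\to S^{4p+3}\to\mathbb HP^p$, this flow runs from Jensen's metric to the round one. We consider solitons with principal orbit $S^{4p+3}\times S^q$, where $2\leq q\leq5$. When $p$ is large, the soliton equation reduces, away from one singular orbit, to the Ricci flow of the principal orbit. The factor $S^{4p+3}$ then becomes round as it shrinks, which is what is needed for the metric to close up smoothly. Near the remaining singular orbit, the limit is a noncompact soliton on $S^3\times\R^{q+1}$. The obstruction to joining the two regions is a cubic polynomial in one parameter, and one of its roots gives a nonconstant $F$.

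Several other ingredients come from earlier work. Solitons on $S^3\times\R^{q+1}$ close to a Ricci-flat cone were found by Angenent and Knopf \cite{AK}, using the oscillation discovered by B\"ohm \cite{Bohm}. We construct such solitons again because we need a degree and an integral estimate for them. The form of the equations and the matching at the zero of the weighted mean curvature are taken from \cite{DHW}, and the scale invariant variables from \cite{DW}. For solitons as limits of Einstein manifolds of growing dimension see \cite{Case}, and for noncompact solitons built on Hopf fibrations see \cite{Wink}.

The paper is organised in the following way. Section \ref{sec:prelim} contains the equations and the tools that we quote. In sections \ref{sec:inner} and \ref{sec:outer}, we construct the solutions which are smooth at each of the two singular orbits. In section \ref{sec:limit}, we study the limit $p=\infty$. In section \ref{sec:glue}, we prove the main theorem, and section \ref{sec:remarks} contains some remarks on the dimension.

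\section{Preliminaries}\label{sec:prelim}

\subsection{The Ricci tensor of the principal orbits}
Every $n\geq10$ can be written as $n=4p+4+q$, with $p\geq1$ and $q\in\{2,3,4,5\}$. We fix $q$ and put
\[
d=4p,\qquad \eps=1/d,\qquad N=q+3,\qquad (d_0,d_1,d_2)=(d,3,q).
\]
The group $Sp(p+1)\times Sp(1)\times SO(q+1)$ acts on $S^n\subset\mathbb H^{p+1}\oplus\R^{q+1}$ with principal orbit $S^{d+3}\times S^q$ and singular orbits $S^{d+3}$ and $S^q$. Let $Q_0$ and $Q_1$ be the horizontal and vertical parts of the unit round metric on $S^{d+3}$, and let $Q_2$ be the unit round metric on $S^q$. By \cite[Chapter 9]{Besse}, the Ricci endomorphism of $x_0Q_0+x_1Q_1+x_2Q_2$ has eigenvalues
\[
r_0=\frac{d+8}{x_0}-\frac{6x_1}{x_0^2},\qquad r_1=\frac2{x_1}+\frac{dx_1}{x_0^2},\qquad r_2=\frac{q-1}{x_2},
\]
with multiplicities $d_i$. The first factor is Einstein when $x_1/x_0$ equals $2/(d+6)$ or $1$.

\subsection{The soliton equations}
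Let $g=dt^2+\sum x_i(t)Q_i$ and $F=F(t)$. Put $L_i=\dot x_i/(2x_i)$ and $\xi=\sum d_iL_i-\dot F$. The isotropy representation has no trivial summand, so the mixed components of \eqref{eq:soliton} vanish. The other components are (see \cite[\S1]{DHW})
\begin{equation}\label{eq:ode}
\dot L_i=-\xi L_i+r_i-1,\qquad \dot\xi=-1-\sum d_iL_i^2 .
\end{equation}
As $\dot\xi\leq-1$, we can use $\xi$ as the independent variable. We write $\Delta=\partial_t^2+\xi\partial_t$. We define the weight $\omega$ by $\dot\omega=\xi\omega$ and $\omega=1$ at $\xi=0$. Note that $\omega\leq1$.

Conversely, given a solution of \eqref{eq:ode}, define
\begin{equation}\label{eq:F}
F=\tfrac12\Big(\xi^2-1-\sum d_i(r_i-1+L_i^2)\Big).
\end{equation}
Since $\sum d_i\dot r_i=-2\sum d_ir_iL_i$, differentiation gives
\begin{equation}\label{eq:dF}
\dot F=\sum d_iL_i-\xi,\qquad \Delta F=-2F .
\end{equation}
Hence $(g,F)$ solves \eqref{eq:soliton}.

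Now let $Y=d+8-x_0$ and $\chi=d/x_0=(1+\eps(8-Y))^{-1}$. Then \eqref{eq:ode} becomes
\begin{equation}\label{eq:sys}
\begin{aligned}
\dot L_1&=-\xi L_1+2/x_1-1+\eps\chi^2x_1,\\
\dot L_2&=-\xi L_2+(q-1)/x_2-1,\\
\dot\xi&=-1-3L_1^2-qL_2^2-\tfrac14\eps\chi^2\dot Y^2,\\
\Delta Y+2Y&=\eps\chi(12x_1-\dot Y^2).
\end{aligned}
\end{equation}
We treat $\eps\geq0$ as a real parameter, on which this system depends analytically. Setting
\[
\tau=\tfrac12\big(\xi^2+N-1-6/x_1-q(q-1)/x_2-3L_1^2-qL_2^2\big),
\]
we have
\begin{equation}\label{eq:Ftau}
F=\tau-\tfrac12\chi Y+\tfrac18\eps\chi^2(12x_1-\dot Y^2),\qquad
\dot F=3L_1+qL_2-\xi-\tfrac12\chi\dot Y .
\end{equation}
Moreover, \eqref{eq:dF} and \eqref{eq:sys} imply
\begin{equation}\label{eq:wr}
\frac{d}{dt}\big(\omega(F\dot Y-Y\dot F)\big)=\eps\chi F(12x_1-\dot Y^2)\,\omega .
\end{equation}

When $\eps=0$, the equations for $x_1,x_2,\xi$ do not involve $Y$. We call them the \emph{limit system}. They are the soliton equations for the principal orbit $S^3\times S^q$, with potential $\tau$, and the computation leading to \eqref{eq:dF} gives
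\begin{equation}\label{eq:tau}
\dot\tau=3L_1+qL_2-\xi,\qquad \Delta\tau=-2\tau .
\end{equation}
In particular, $Y=2\beta\tau$ solves the last equation of \eqref{eq:sys} for every constant $\beta$, and then $F=(1-\beta)\tau$. The limit system has the following solution, which we call \emph{the cone}:
\[
x_1=\frac{2t^2}{N-1},\qquad x_2=\frac{(q-1)t^2}{N-1},\qquad \xi=\frac Nt-t,\qquad \tau=\frac{t^2-N-1}2 .
\]
On the cone, $\omega$ is a constant multiple of $t^Ne^{-t^2/2}$.

Finally, where $\xi\neq0$, let $'$ denote $d/ds$, with $ds=\xi\,dt$. Put
\[
W=\xi^{-2},\qquad X_i=L_i/\xi,\qquad \nu=-\dot\xi/\xi^2=W+\sum d_iX_i^2 .
\]
Then \eqref{eq:ode} reads
\begin{equation}\label{eq:DW}
X_i'=(\nu-1)X_i+(r_i-1)W,\qquad x_i'=2X_ix_i,\qquad W'=2\nu W .
\end{equation}
With $\sigma=\log|\xi|$, we have $d\sigma=-\nu\,ds$ and $d\log\omega/d\sigma=-1/\nu$.

\subsection{Some standard tools}
We will use the following two theorems.

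\smallskip\noindent\emph{The Briot--Bouquet theorem} \cite[Chapter 4]{IKSY}. Let $G(T,u)$ be analytic, with $G(0,u_0)=0$, and suppose that no eigenvalue of $\partial_uG(0,u_0)$ is a positive integer. Then $T\,du/dT=G(T,u)$ has a unique analytic solution with $u(0)=u_0$. If $G$ and $u_0$ depend analytically on parameters, then so does the solution.

\smallskip\noindent\emph{Fenichel's theorem} \cite{Fenichel}, \cite[Theorem 2]{Jones}. Consider a smooth system $v'=f(v,y,\iota)$, $y'=\iota\,\tilde f(v,y,\iota)$. Suppose that $f(\Phi_0(y),y,0)=0$ for a smooth map $\Phi_0$, defined near a compact convex set, and that $\partial_vf$ has no eigenvalue on the imaginary axis at these points. Then, for small $\iota>0$, the system is tangent to the graph of a $C^3$ map $v=\Phi(y)$ over that set.

\smallskip
Let $\Psi$ be a continuous map from an open subset of $\R^k$ to $\R^k$. A compact set $Z$ of zeros of $\Psi$ is \emph{isolated} if some neighbourhood of it contains no other zero. We write $\deg(\Psi,Z)$ for the Brouwer degree on a small such neighbourhood. It changes at most by a sign if $\Psi$ is multiplied by a continuous invertible matrix whose determinant has constant sign. Throughout, $C$ denotes a positive constant which may change from line to line.

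\section{When the round factor collapses}\label{sec:inner}
We begin with the solutions for which $S^q$ collapses at $t=0$. For a fixed dimension, this initial value problem is solved in \cite{BuzanoIVP}. We also need the dependence on $\eps$.

\begin{lemma}\label{lem:inner}
For $\delta>0$, $a,\alpha\in\R$ and small $\eps$, the system \eqref{eq:sys} has a solution near $t=0$ such that $x_1$, $Y$, $x_2/t^2$ and $t\xi$ are analytic in $(t^2,\delta,a,\alpha,\eps)$ and, at $t=0$,
\[
x_1=\delta,\quad Y=2\alpha a,\quad \frac{x_2}{t^2}=1,\quad t\xi=q,\quad \frac{3L_1+qL_2-\xi}{t}=-\frac{2a}{q+1}.
\]
If $\eps=1/(4p)$, then $g$ and $F$ are smooth across the singular orbit $S^{d+3}$. If $\eps=0$, then $\tau(0)=a$ and $Y=2\alpha\tau$.
\end{lemma}

\begin{proof}
Put $T=t^2$ and $D=t\,d/dt=2T\,d/dT$, and substitute
\[
x_2=Te^{2Tk},\quad L_1=tl_1,\quad L_2=\frac1t+tl_2,\quad \xi=\frac qt+tb,\quad \dot Y=ty .
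\]
Up to analytic terms divisible by $T$, the system becomes $Dx_1=DY=0$ and
\begin{gather*}
Dk=l_2-2k,\qquad Db=-2ql_2-b-1,\\
Dl_2=-2(q-1)k-(q+1)l_2-b-1,\\
Dl_1=-(q+1)l_1+r_1-1,\qquad Dy=-(q+1)y-2Y+12\eps\chi x_1 .
\end{gather*}
The zeros of the right-hand side are parametrised by arbitrary values of $x_1$, $Y$ and $l_2$. At such a zero $3l_1+ql_2-b=3l_1+3ql_2+1$, so the last initial condition determines $l_2$. The eigenvalues of the Jacobian are $0$, $-3$ and $-(q+1)$, so the Briot--Bouquet theorem applies.

The functions $x_0$, $x_1$, $x_2/t^2$ and $F$ are even and $x_2/t^2\to1$, which gives smoothness. Let $\eps=0$. Then \eqref{eq:tau} gives $(q+1)\ddot\tau(0)=-2\tau(0)$, so $\tau(0)=a$. If $\Delta u=-2u$, then
\begin{equation}\label{eq:energy}
\frac{d}{dt}(\dot u^2+2u^2)=-2\xi\dot u^2 .
\end{equation}
Applying this to $u=Y-2\alpha\tau$, we find that $u=0$.
\end{proof}

We will call these the \emph{inner solutions}.

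\section{When the Hopf sphere collapses}\label{sec:outer}
We now construct the \emph{outer solutions}, for which $S^{d+3}$ collapses as $\xi\to-\infty$.

\begin{proposition}\label{prop:outer}
There exist $R\geq5$, $\eps_0>0$, a neighbourhood $\mathcal B$ of a point $\zeta^*\in\R^2$, and solutions of \eqref{eq:sys} which are defined for $\xi\in(-\infty,0]$, depend continuously on $(\zeta,\beta,\eps)\in\mathcal B\times[\frac12,2]\times[0,\eps_0]$, and have the following properties.
\begin{enumerate}
\item Let $\eps=0$. Then $Y=2\beta\tau$. The solution of the limit system does not depend on $\beta$, is $C^2$ in $\zeta$, and is the cone when $\zeta=\zeta^*$. The pair $(\xi^2/x_1,\xi^2/x_2)$ equals $\zeta$ at $\xi=-R$. For $\xi\leq-R$ and $i=1,2$, we have $\xi^2/x_i\in[\frac18,8]$, and $\xi^2/x_i$, $\xi L_i$ and their $\zeta$-derivatives at fixed $\xi$ are bounded.
\item Uniformly in the parameters,
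\[
\omega\leq C(1+|\xi|)^{-10},\qquad |\chi F(12x_1-\dot Y^2)|\leq C(1+|\xi|)^6 .
\]
\item If $\eps=1/(4p)$, the solution extends to a smooth soliton across the singular orbit $S^q$, in charts which are $C^2$-compatible with the standard ones.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: new variables.} Let $\mu=\eps+W$ and $\theta=\eps/\mu$, so that $\eps=\theta\mu$ and $W=(1-\theta)\mu$. Define
\[
v_0=-\frac{\chi\dot Y}{2\xi},\qquad z_0=\chi YW,\qquad v_i=\frac{X_i}{\mu},\qquad z_i=\frac{W}{\mu^2x_i}\qquad(i=1,2),
\]
and
\[
m=1-\theta+\theta z_0,\qquad \kappa=\frac{m^2}{(1+8\theta\mu)^2z_1},\qquad
\hat\nu=1-\theta+\theta v_0^2+\mu(3v_1^2+qv_2^2).
\]
Then $X_0=\eps v_0$, $\nu=\mu\hat\nu$, $(d+8)W/x_0=\mu m$ and $dx_1W/x_0^2=\eps\kappa$. Hence \eqref{eq:DW} becomes
\begin{equation}\label{eq:fast}
\begin{aligned}
v_0'&=(\nu-1)v_0+z_0-6\theta\mu\kappa,\\
v_1'&=((2\theta-1)\nu-1)v_1+\theta\kappa-(1-\theta)+2\mu z_1,\\
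v_2'&=((2\theta-1)\nu-1)v_2-(1-\theta)+(q-1)\mu z_2,\\
z_0'&=2\mu(\hat\nu z_0-mv_0),\qquad z_i'=2\mu z_i((2\theta-1)\hat\nu-v_i)\quad(i=1,2),\\
\theta'&=-2\theta(1-\theta)\nu,\qquad \mu'=2(1-\theta)\mu\nu .
\end{aligned}
\end{equation}
This system is smooth at $\theta=0$, which is the case $\eps=0$, and at $\theta=1$. At $\mu=0$ it has the manifold of equilibria
\begin{equation}\label{eq:crit}
v_0=z_0,\qquad v_1=\theta m^2/z_1-(1-\theta),\qquad v_2=-(1-\theta).
\end{equation}

\emph{Step 2: the Ricci flow.} Equations \eqref{eq:crit} are the leading part of $\xi L_i=r_i-1$, which is the normalised Ricci flow of the principal orbit, up to a change of time. Write the equations for $\theta$ and $z$ in the variable $\sigma$, and then insert \eqref{eq:crit} and $\mu=0$. With $\hat\nu=1-\theta+\theta z_0^2$ and $c=2(1-\theta)+(2\theta-1)z_0^2$, we obtain
\begin{equation}\label{eq:slow}
\frac{d}{d\sigma}(\theta,z_0,z_1,z_2)=\frac{2\theta}{\hat\nu}\big((1-\theta)\hat\nu,\ z_0^2(1-z_0),\ m^2-cz_1,\ -cz_2\big).
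\end{equation}
Drop the common factor $2\theta/\hat\nu$, and start with $\theta\in[0,1]$ and $z_0,z_1>0$. Then $\theta$ and $z_0$ tend monotonically to $1$, so $m$ and $c$ tend to $1$. The equations for $z_1$ and $z_2$ are linear. They show that $z_1$ stays positive, $z_1\to1$ and $z_2\to0$. Hence the solution converges to $(1,1,1,0)$, which is a sink of \eqref{eq:slow} with all eigenvalues equal to $-2$. The ratio $x_1/x_0=\theta m/z_1$ tends to the round value $1$. This is the limit as $d\to\infty$ of the behaviour found in \cite[\S4.1]{Buzano}.

The convergence is locally uniform. So we can choose a compact convex set $K\subset\{z_0>0,\,z_1>0,\,1-\theta+\theta z_0^2>0\}$ whose interior contains the closure of the union of the forward orbits starting in $[0,1]\times[\frac18,8]^3$.

\emph{Step 3: the slow manifold.} Write $\mu=\iota\tilde\mu$, apply Fenichel's theorem with $y=(\theta,z,\tilde\mu)\in K\times[-1,1]$, and fix $\iota$. We get a graph $v=\Phi(\theta,z,\mu)$ over $K\times[0,\mu_0]$, for some $\mu_0>0$, to which \eqref{eq:fast} is tangent. At $\mu=0$, tangency forces the graph to be \eqref{eq:crit}. For $v$ in a fixed large ball,
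\[
(v-\Phi)'=(-1+O(\mu))(v-\Phi).
\]
After decreasing $\mu_0$, we therefore have the following property.
\begin{itemize}
\item[$(*)$] A solution which stays over $K\times[0,\mu_0]$, with $v$ in this ball, for all $s\leq s_0$ lies on the graph.
\end{itemize}
We may also assume that $\hat\nu>0$ and $\nu\leq\frac1{10}$ on the graph.

On the graph, $dz/d\sigma=G(\theta,z,\mu)$, where $G$ is $C^3$ and agrees with \eqref{eq:slow} at $\mu=0$. Thus $|G|+|\partial_zG|\leq C(\theta+\mu)$. On an interval where $|\xi|\geq R$ and $\theta\leq\theta_0\leq\frac12$, we have $\mu\leq2\xi^{-2}$ and $d\theta/d\sigma\geq\theta$, so
\begin{equation}\label{eq:neck}
\int(\theta+\mu)\,d\sigma\leq\theta_0+R^{-2}.
\end{equation}
Fix $\theta_0$ small and $R$ large. Then a solution on the graph with $z\in[\frac14,6]^3$ at $\xi=-R$ has $z\in[\frac18,8]^3$ as long as $\theta\leq\theta_0$. If $\eps=0$, this holds for all $\xi\leq-R$, and \eqref{eq:neck} also bounds the derivative of $z$ with respect to its initial value.

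If $\eps>0$ is small, the solution reaches $\theta=\theta_0$. From then on $\mu=\eps/\theta$, so $(\theta,z)$ satisfies an autonomous system which converges in $C^1$ to \eqref{eq:slow} as $\eps\to0$. By step 2, for small $\eps$ the solution stays in $K$ and converges, with error $O(|\xi|^{-3/2})$, to the unique equilibrium near $(1,1,1,0)$. Substitution shows that
\begin{equation}\label{eq:pole}
\theta=1,\quad\mu=\eps,\quad v=\frac{(d,d,0)}{d+3},\quad z=\frac{(d(d+8),d^2,0)}{(d+3)^2}
\end{equation}
is an equilibrium of \eqref{eq:fast}. By $(*)$ it lies on the graph, so it is the limit.

\emph{Step 4: the family.} Let $\zeta^*$ be the value of $(z_1,z_2)$ on the cone at $\xi=-R$. It is close to $(\frac{N-1}2,\frac{N-1}{q-1})$. For $\eps=0$ and $\zeta$ near $\zeta^*$, take the solution on the graph with $z=(1,\zeta)$ at $\xi=-R$, and replace its component $Y$ by $2\beta\tau$. The new solution has $z_0,v_0=\beta+O(\xi^{-2})$, so it lies on the graph by $(*)$. The same applies to the cone, which is therefore the solution with $\zeta=\zeta^*$.

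For $\eps>0$, take the solution on the graph with the same value of $z$ at $\xi=-R$ as the solution just defined. After shrinking $\mathcal B$ and $\eps_0$, all these solutions extend to $\xi=0$, because the cone does. This proves (i).

The bound $\nu\leq\frac1{10}$ gives the estimate for $\omega$. As $v$, $z$, $1/z_1$ and $1/m$ are bounded, step 1 and \eqref{eq:F} show that $\chi$, $x_1$, $\dot Y^2$ and $F$ are $O(\xi^2)$ for $\xi\leq-R$. This proves (ii).

\emph{Step 5: smoothness.} Fix $\eps=1/(4p)$. The $t$-derivative of $1/\xi$ is $\nu$, which tends to $1/(d+3)$. So $t$ has a finite limit as $\xi\to-\infty$, and the remaining distance is $\bar t=(d+3)|\xi|^{-1}(1+O(|\xi|^{-3/2}))$. The variables in \eqref{eq:fast} differ from \eqref{eq:pole} by $O(\bar t^{\,3/2})$, and their $s$-derivatives satisfy the same bound. In particular, $L_2$ and $\dot F$ are $O(\bar t^{\,1/2})$, so $x_2$ and $F$ have limits $\bar x_2>0$ and $\bar F$. For $j\leq2$, the $j$-th derivative of each of
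\[
x_0/\bar t^{\,2}-1,\qquad x_1/\bar t^{\,2}-1,\qquad x_2-\bar x_2,\qquad F-\bar F
\]
is then $O(\bar t^{\,3/2-j})$.

In Cartesian coordinates on $\R^{d+4}$, the tensors $\bar t^{\,2}Q_0$ and $\bar t^{\,2}Q_1$ are homogeneous of degree zero. As $n+1<2(d+4)$, it follows that $g$ and $F$ extend across $\{0\}\times S^q$ in the class $C^{1,1/2}\cap W^{2,n+1}$. Harmonic coordinates for $g$ are of class $W^{3,n+1}\subset C^2$. In them, \eqref{eq:dF} and \eqref{eq:soliton} give, almost everywhere,
\[
g^{ab}\partial_a\partial_bF=|\nabla F|^2-2F,\qquad
g^{ab}\partial_a\partial_bg=2\Hess F-2g+\mathcal Q(g,\partial g),
\]
with $\mathcal Q$ quadratic in $\partial g$; see \cite{DK}. Elliptic regularity, applied alternately to the two equations, shows that $F$ and $g$ are smooth.
\end{proof}

\section{When the dimension is infinite}\label{sec:limit}
In this section $\eps=0$, and we only consider the limit system.

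\subsection{Linearisation at the cone}
Define $\rho>0$ and $h$ by
\[
x_1=\frac{2\rho^2}{N-1}e^{qh/N},\qquad x_2=\frac{(q-1)\rho^2}{N-1}e^{-3h/N}.
\]
Then $h=\log(r_2/r_1)$, and the limit system is
\begin{equation}\label{eq:rhoh}
\begin{gathered}
\Delta h=2(r_1-r_2),\qquad \Delta\log\rho=\frac{N-1}{\rho^2}\cdot\frac{3e^{-qh/N}+qe^{3h/N}}{N}-1,\\
\dot\xi=-1-N\frac{\dot\rho^2}{\rho^2}-\frac{3q}{4N}\dot h^2 .
\end{gathered}
\end{equation}
The set $h=\dot h=0$ is invariant, and $h$ enters the last two equations only to second order. When $h\equiv0$, differentiating the equation for $\rho$ gives
\[
\dddot\rho+(\xi-2\dot\rho/\rho)\ddot\rho=(N-1)\dot\rho(\dot\rho^2-1)/\rho^2 .
\]

We use $u=(\dot\rho,\ddot\rho)$ and $\eta=(h,\dot h)$ as coordinates on a level set of $\xi$ near the cone. This is possible because \eqref{eq:rhoh} expresses $\ddot\rho$ in terms of $\rho,\dot\rho,h,\xi$, with $\partial\ddot\rho/\partial\rho=-1-N/\rho^2$ on the cone. Both $u$ and $\eta$ are constant on the cone, so their first variations at fixed $\xi$ and at fixed $t$ agree. The variations $\phi$ of $\dot\rho$ and $\psi$ of $h$ satisfy
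\begin{equation}\label{eq:lin}
\ddot\phi+\Big(\frac{N-2}t-t\Big)\dot\phi=\frac{2(N-1)}{t^2}\phi,\qquad
\ddot\psi+\Big(\frac Nt-t\Big)\dot\psi=-\frac{2(N-1)}{t^2}\psi .
\end{equation}
At $t=0$, the exponents for $\phi$ are $2$ and $1-N$. Those for $\psi$ are the roots of
\begin{equation}\label{eq:ind}
k^2+(N-1)k+2(N-1)=0,
\end{equation}
which are not real, because $N\leq8$. We call a solution \emph{tempered} if it and its derivative grow at most polynomially as $t\to\infty$.

Let $(u_\out,\eta_\out)(\zeta)$ be the value of the outer solution at $\xi=0$. Let $h_R(\zeta)=\log((q-1)\zeta_2/(2\zeta_1))$ be its value of $h$ at $\xi=-R$.

\begin{lemma}\label{lem:lin}
Each equation in \eqref{eq:lin} has a one-dimensional space of tempered solutions, and the sum of these spaces is the tangent plane to the outer family at $\zeta^*$. A nonzero tempered $\phi$ is asymptotic to a nonzero multiple of $t^{1-N}$ as $t\to0$. Moreover, near $\zeta^*$ we have $\eta_\out(\zeta)=h_R(\zeta)e(\zeta)$, where $e$ is $C^1$ and nowhere zero.
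\end{lemma}

\begin{proof}
The Wronskian of each equation is a power of $t$ times $e^{t^2/2}$, so each space has dimension at most one. By proposition \ref{prop:outer}(i), the tangent plane is two-dimensional and consists of tempered pairs $(\phi,\psi)$. This proves the first statement. If a tempered $\phi$ is $O(t^2)$ at $0$, we multiply its equation by $\phi\,t^{N-2}e^{-t^2/2}$ and integrate by parts to get $\phi=0$. This proves the second.

Suppose that $h_R(\zeta)=0$, and let $\|\cdot\|$ be the norm of $L^2(\omega\,dt)$ on $\xi\leq-R$. There $r_1,r_2\leq32R^{-2}$, so $|\Delta h|\leq64R^{-2}|h|$ and hence $\|\dot h\|\leq8R^{-1}\|h\|$. On the other hand,
\[
R\|h\|^2\leq-\int h^2\dot\omega\,dt\leq2\|h\|\,\|\dot h\| .
\]
As $R\geq5$, we get $h\equiv0$. Thus $\eta_\out$ is divisible by $h_R$. The quotient is nonzero at $\zeta^*$ by the first statement.
\end{proof}

\subsection{Inner solutions with a small singular orbit}
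Let $a^*=-(N+1)/2$, which is the value of $\tau$ at the tip of the cone.

\begin{lemma}\label{lem:small}
For $a$ near $a^*$, there is an analytic family $\Gamma_a$ of solutions with $h\equiv0$, defined for $\xi\in[0,\infty)$, with the following properties.
\begin{enumerate}
\item $\Gamma_{a^*}$ is the cone, and $\partial_a\Gamma_a$ at $a^*$ is given by a nonzero solution $\phi$ of \eqref{eq:lin} which is bounded as $t\to0$.
\item For small $\delta$, the inner solution with parameters $(\delta,a)$ reaches $\xi=0$. As $\delta\to0$, it converges to $\Gamma_a$ on compact $\xi$-intervals, and the number of zeros of $h$ tends to infinity, both uniformly in $a$.
\item On $\xi\geq0$, the functions $\tau$, $x_1$ and $(1+\xi)t$ of these inner solutions are uniformly bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
With $A_i=r_iW$, for $i=1,2$, the system \eqref{eq:DW} is polynomial:
\begin{equation}\label{eq:poly}
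X_i'=(\nu-1)X_i+A_i-W,\qquad A_i'=2(\nu-X_i)A_i,\qquad W'=2\nu W,
\end{equation}
where $\nu=W+3X_1^2+qX_2^2$. Let
\begin{align*}
H&=3X_1+qX_2=1+\dot\tau/\xi,\\
E&=\tau W=\tfrac12\big(1+(N-1)W-3A_1-qA_2-3X_1^2-qX_2^2\big).
\end{align*}

The tip of the cone is the equilibrium $P$ given by $X_i=1/N$, $A_i=(N-1)/N^2$, $W=0$. Its eigenvalues, multiplied by $N$, are $2$, $2$, $1-N$ and the roots of \eqref{eq:ind}. The first three belong to the invariant subspace $\{X_1=X_2,\,A_1=A_2\}$, which therefore contains the unstable manifold. Since $E'=2\nu E+W(H-1)$, the functions $W$ and $E$ are coordinates on this manifold, and the linear part of the flow on it is $2/N$ times the identity. By Poincar\'e's linearisation theorem, its orbits are rays in suitable analytic coordinates tangent to $(W,E)$. So there is exactly one orbit $\Gamma_a$ leaving $P$ with $W>0$ and $\tau=E/W\to a$. Its $a$-derivative at fixed $W$ is nonzero and $O(W)$. As $\dot\rho$ is a smooth function of $(X,A)$ near $P$, (i) follows.

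Now consider an inner solution on $\xi\geq1$. By \eqref{eq:energy}, $\tau$ and $\dot\tau$ are bounded independently of $\delta$. Hence $E=O(W)$ and $H=1+O(1/\xi)$. It follows that $X_i$ and $A_i$ are bounded and $\nu\geq1/C$. In particular, the solution reaches $\xi=1$ and $t\leq C/\xi$. For $\Lambda=A_1^3A_2^q$, we have
\[
(\log\Lambda)'=2(N\nu-H)\geq2H(H-1)\geq-C/\xi .
\]
Since $(1/\xi)'=\nu/\xi$, there is a constant $C_1$, independent of $\delta$, such that
\begin{equation}\label{eq:mono}
\log\Lambda+C_1/\xi\quad\text{is nondecreasing in }s .
\end{equation}

Rescale $t$ by $\delta^{-1/2}$ and $x_i$ by $\delta^{-1}$. This does not change $X_i$ or $A_i$. It replaces the constant terms $-1$ in the limit system by $-\delta$, and the initial values $(\delta,a)$ by $(1,\delta a)$. The proof of lemma \ref{lem:inner} applies to this problem up to and including $\delta=0$. So, after translating $s$, the inner solutions converge on compact $s$-intervals to an orbit $\gamma$ of \eqref{eq:poly}. This orbit is independent of $a$, has $A_i>0$, and lies in the compact set
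\[
\Sigma=\{W=E=0,\ H=1,\ A_1,A_2\geq0\}.
\]

The orbit $\gamma$ is B\"ohm's Ricci-flat metric \cite{Bohm}, and we recall why it converges to $P$. Along it, $(\log\Lambda)'=2(N\nu-1)\geq0$, with equality only if $X_1=X_2$. So $X_1\equiv X_2$ on its limit set. This forces $A_1=A_2$ there, and the limit set is $\{P\}$. Moreover, $h=\log(A_2/A_1)$ is not identically zero and satisfies $h''=(\nu-1)h'+2(A_1-A_2)$. Regarded as a linear equation for $h$, this converges to
\[
h''+(1-1/N)h'+2(N-1)N^{-2}h=0,
\]
whose characteristic roots are not real. Hence $h$ has infinitely many simple zeros along $\gamma$, which proves the statement about zeros.

Let $\delta_j\to0$ and $a_j\to a$. A subsequence of the inner solutions converges on compact $\xi$-intervals in $[1,\infty)$. By \eqref{eq:mono} and the convergence of $\gamma$ to $P$, the limit satisfies $\log\Lambda+C_1/\xi\geq\log\Lambda(P)$. As $\xi\to\infty$, it approaches $\Sigma$. By the inequality of the means, $P$ is the only maximum point of $\Lambda$ on $\Sigma$, so the limit solution tends to $P$. It also satisfies $|\tau-a|\leq C/\xi$, so it is $\Gamma_a$. Continuous dependence on $0\leq\xi\leq1$ completes the proof of (ii).

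It remains to bound $x_1$. Up to a fixed rescaled time, $x_1=O(\delta)$. Afterwards, and while $\xi\geq1$, \eqref{eq:mono} bounds $A_1$ from below, so $x_1=2W/A_1$ is bounded. On $0\leq\xi\leq1$ we use (ii).
\end{proof}

\subsection{Complete solutions}
Let $(u_\inn,\eta_\inn)(\delta,a)$ be the value of the inner solution at $\xi=0$, and define
\[
\Psi(\delta,a,\zeta)=(u_\inn-u_\out,\ \eta_\inn-\eta_\out)\in\R^4 .
\]
A zero of $\Psi$ is a complete soliton on $S^3\times\R^{q+1}$.

\begin{proposition}\label{prop:degree}
For every large integer $j$, there is an isolated compact set $Z_j$ of zeros of $\Psi$ with $\deg(\Psi,Z_j)=\pm1$. As $j\to\infty$, $(\delta,a,\zeta)\to(0,a^*,\zeta^*)$ uniformly on $Z_j$.
\end{proposition}

\begin{proof}
By lemma \ref{lem:small}, the map
\[
\Psi_1=\big(u_\inn-u_\out,\ \langle\eta_\inn-\eta_\out,e\rangle\big)\in\R^3
\]
extends continuously to $\delta=0$, where its last component is $-h_R|e|^2$. The derivative of $\Psi_1(0,\cdot,\cdot)$ at $(a^*,\zeta^*)$ is invertible. Indeed, an element of its kernel gives $\psi=0$ and a tempered $\phi$ which is bounded at $0$, so it vanishes by lemmas \ref{lem:lin} and \ref{lem:small}(i). Choose a small closed ball $B$ about $(a^*,\zeta^*)$ containing no other zero of $\Psi_1(0,\cdot,\cdot)$. Then choose $\delta_0>0$ such that $\Psi_1\neq0$ on $[0,\delta_0]\times\partial B$.

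Along an inner solution, the vector $(h,-\dot h)$ never vanishes, and it lies in the first quadrant for small $t$. Follow its argument continuously from there, and let $\vartheta(\delta,a)$ be the value at $\xi=0$. The argument is strictly increasing at each zero of $h$. So $\vartheta\to\infty$ as $\delta\to0$, uniformly in $a$. Let $\vartheta_e(\zeta)$ be a continuous argument of $(e_1,-e_2)$ on $B$.

For large $j$, the function $\vartheta-\vartheta_e-j\pi$ is negative on $\{\delta_0\}\times B$ and positive on $\{\delta_j\}\times B$, for some $\delta_j\in(0,\delta_0)$. Hence $(\Psi_1,\vartheta-\vartheta_e-j\pi)$ has degree $\pm1$ on $[\delta_j,\delta_0]\times B$. Let $Z_j$ be its zero set.

Near $Z_j$, the function $\det(\eta_\inn-\eta_\out,e)=\det(\eta_\inn,e)$ is $\vartheta-\vartheta_e-j\pi$ times a nonvanishing continuous function of constant sign. So $Z_j$ is an isolated set of zeros of $\Psi$, of degree $\pm1$. Finally, $\vartheta$ is bounded when $\delta$ is bounded away from zero. Thus $\delta\to0$ on $Z_j$, and then $(a,\zeta)\to(a^*,\zeta^*)$ by the choice of $B$.
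\end{proof}

\subsection{An integral ratio}
For a complete solution, integration of $\Delta\tau^3=6\tau\dot\tau^2-6\tau^3$ gives
\begin{equation}\label{eq:cube}
\int\tau\dot\tau^2\omega\,dt=\int\tau^3\omega\,dt .
\end{equation}
The boundary term at infinity vanishes because $\omega$ decays like a Gaussian in $\xi$, by proposition \ref{prop:outer}(i).

\begin{lemma}\label{lem:beta}
For large $j$, every solution in $Z_j$ has $\int\tau^3\omega\,dt>0$, and the equation
\[
\beta_*^2\int\tau^3\omega\,dt=3\int\tau x_1\omega\,dt
\]
defines a number $\beta_*\in(\frac12,2)$ with $\beta_*\neq1$.
\end{lemma}

\begin{proof}
By lemma \ref{lem:small} and proposition \ref{prop:outer}(i), both integrals converge to those of the cone as $j\to\infty$. On the cone,
\[
\int\tau^3\omega\,dt=\int\tau t^2\omega\,dt=2\int\tau^2\omega\,dt>0 .
\]
Hence $\beta_*^2\to6/(N-1)$, which is $\frac32,\frac65,1,\frac67$ for $q=2,3,4,5$, respectively. This proves the lemma unless $q=4$.

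Let $q=4$, and suppose that $\beta_*=1$ at points $(\delta_j,a_j,\zeta_j)\in Z_j$ for infinitely many $j$. These solutions are not the cone, so $\lambda_j=|\zeta_j-\zeta^*|>0$. We may assume that $(\zeta_j-\zeta^*)/\lambda_j$ converges. The limit defines a nonzero tempered pair $(\phi,\psi)$. Write $[f]$ for the difference between a quantity $f$ on the $j$-th solution and on the cone, at the same value of $\xi$. Then $[f]/\lambda_j$ converges to the corresponding first variation on compact $\xi$-intervals.

We first control these differences for large $\xi$. In the variable $\sigma$, the eigenvalues of \eqref{eq:poly} at $P$ have real part at most $N-1$. Gronwall's inequality therefore gives, for a fixed large $\xi_0$,
\begin{equation}\label{eq:gron}
|[X_i]|+|[A_i]|\leq C\lambda_j\xi^{N-1/2}\qquad\text{for }\xi_0\leq\xi\leq\xi_j:=\lambda_j^{-1/N}.
\end{equation}
Here the right-hand side is at most $C\xi_j^{-1/2}$, so the solution does remain near $P$ on this interval. The same bound holds for $[\nu]$, $[\log x_1]$ and $[\log\rho]$. It also holds for $[\log\omega]$ and $[\tau]$, by integration of $d\log\omega/d\sigma=-1/\nu$ and $d\tau/d\sigma=(1-H)/\nu$.

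Let $f$ be one of $\tau$, $\tau^3$ and $\tau x_1$. We have $dt=|d\xi|/(\nu\xi^2)$, and $\omega=O(\xi^{-N})$ on the cone. Hence
\[
\big|[f\omega/(\nu\xi^2)]\big|\leq C\lambda_j\xi^{-5/2}\qquad\text{for }\xi_0\leq\xi\leq\xi_j .
\]
By lemma \ref{lem:small}(iii), the region $\xi\geq\xi_j$ contributes at most $C\omega(\xi_j)/\xi_j=O(\lambda_j^{1+1/N})$ to $\int f\omega\,dt$. On $\xi\leq\xi_0$, proposition \ref{prop:outer}(i) dominates the difference quotients by a polynomial times a Gaussian. Therefore $[\int f\omega\,dt]/\lambda_j$ converges to the integral of the first variation.

Next we show that $\phi=0$. At $\xi=\xi_1$, we have $\omega\dot\tau=-2\int_{\xi\geq\xi_1}\tau\omega\,dt$, both on the $j$-th solution and on the cone. By the estimates above, the first variation of $\omega\dot\tau$ is $O(\xi_1^{-3/2})$. On the other hand, \eqref{eq:rhoh} gives, up to terms quadratic in $h$,
\[
\dot\tau\dot\rho=(N-1)(\dot\rho^2-1)/\rho+\ddot\rho+\rho .
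\]
So, as $t\to0$ on the cone, the same variation equals
\[
\omega\big(2(N-1)\phi/t+\dot\phi\big)+O(t^{3/2}).
\]
If $\phi\neq0$, then $\phi\sim ct^{1-N}$ and $\dot\phi\sim c(1-N)t^{-N}$ with $c\neq0$, by lemma \ref{lem:lin}. The variation would then have a nonzero limit, which is impossible.

Thus $\phi=0$ and $\psi\neq0$. The first variations of $\rho$, $\tau$ and $\omega\,dt$ vanish, and that of $x_1$ is $qx_1\psi/N$. On the cone, $3x_1=t^2$. So the assumption $\beta_*=1$ implies that, on the cone,
\[
\int\tau t^2\psi\,\omega\,dt=0 .
\]
Let $M_k=\int t^k\psi\,\omega\,dt$. By \eqref{eq:ind}, $|\psi|+t|\dot\psi|=O(t^{(1-N)/2})$ at $0$, so we can integrate \eqref{eq:lin} by parts against $t^k\omega$. This gives
\[
kM_k=\big(k(k+N-1)+2(N-1)\big)M_{k-2},\qquad k\geq2 .
\]
Therefore $0=M_4-(N+1)M_2=\frac12(N+3)M_2$, and so $M_{2k}=0$ for all $k\geq1$. By completeness of the Laguerre polynomials, the polynomials in $t^2$ are dense in $L^2(\omega\,dt)$. Hence $t^2\psi=0$, which is a contradiction.
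\end{proof}

\section{Joining the two families}\label{sec:glue}

\begin{theorem}\label{thm:main}
For every $k\geq1$ there exists $n_0$ such that, for every $n\geq n_0$, the standard sphere $S^n$ carries at least $k$ pairwise non-homothetic shrinking gradient Ricci solitons which are not Einstein. If $n=4p+4+q$, with $2\leq q\leq5$, they are invariant under a cohomogeneity one action of $Sp(p+1)\times Sp(1)\times SO(q+1)$.
\end{theorem}

\begin{proof}
It is enough to treat each $q$ separately. Fix a large $j$. We consider the inner solution with parameters $(\delta,a,\alpha,\eps)$ and the outer solution with parameters $(\zeta,\beta,\eps)$. Here $(\delta,a,\zeta)$ is near $Z_j$, $\alpha,\beta\in(\frac12,2)$ and $\eps$ is small, so both solutions reach $\xi=0$. Define
\[
\Theta_\eps(\delta,a,\zeta,\alpha,\beta)=\big(u_\inn-u_\out,\ \eta_\inn-\eta_\out,\ \dot Y_\inn-\dot Y_\out,\ J\big)\in\R^6 .
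\]
The first five components are evaluated at $\xi=0$, and $u$ and $\eta$ are the same functions of $x_1,x_2,L_1,L_2$ as in section \ref{sec:limit}. The last component is
\[
J=\Big(\int_\inn+\int_\out\Big)\chi F(12x_1-\dot Y^2)\,\omega\,dt .
\]
By proposition \ref{prop:outer}(ii), the bound $dt\leq|d\xi|$ and dominated convergence, $\Theta_\eps$ is jointly continuous in all the parameters, including at $\eps=0$.

We first check that, for small $\eps=1/(4p)$, a zero of $\Theta_\eps$ is a soliton on $S^n$. The weight $\omega$ vanishes at both singular orbits, so \eqref{eq:wr} gives
\[
\eps J=(F\dot Y-Y\dot F)_\inn-(F\dot Y-Y\dot F)_\out .
\]
Hence the two solutions have the same values of $x_1$, $x_2$, $L_1$, $L_2$, $\dot Y$ and $F\dot Y-Y\dot F$ at $\xi=0$. By \eqref{eq:Ftau}, the derivative of the last quantity with respect to $Y$ is $-(3L_1+qL_2)+O(\eps)$, uniformly for bounded $Y$. This is close to $-\sqrt N$, so the two values of $Y$ agree as well. The solutions therefore join. By lemma \ref{lem:inner} and proposition \ref{prop:outer}(iii), we obtain a smooth soliton on a manifold which is $C^2$-diffeomorphic, and hence diffeomorphic, to $S^n$.

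We now find zeros. The first four components of $\Theta_0$ are $\Psi$. Over a point of $Z_j$, the fifth is $2(\alpha-\beta)\dot\tau$, where $\dot\tau$ is close to $\sqrt N$. When $\alpha=\beta$, we have $F=(1-\beta)\tau$ and $Y=2\beta\tau$ everywhere. By \eqref{eq:cube}, the sixth component is then
\begin{equation}\label{eq:cubic}
J=4(1-\beta)(\beta_*^2-\beta^2)\int\tau^3\omega\,dt .
\end{equation}
So the last two components vanish at $\alpha=\beta=\beta_*$. Their Jacobian determinant with respect to $(\alpha,\beta)$ at this point is
\[
16\,\dot\tau|_{\xi=0}\;\beta_*(\beta_*-1)\int\tau^3\omega\,dt,
\]
which is nonzero by lemma \ref{lem:beta}.

The set $Z_j$ is the disjoint union of the compact sets $\{\beta_*>1\}$ and $\{\beta_*<1\}$. By proposition \ref{prop:degree}, one of them, say $Z$, has $\deg(\Psi,Z)\neq0$. The determinant above has constant sign on $Z$. Let $\widehat Z$ be the graph $\alpha=\beta=\beta_*$ over $Z$. By the implicit function theorem in $(\alpha,\beta)$, it is an isolated set of zeros of $\Theta_0$, and
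\[
\deg(\Theta_0,\widehat Z)=\pm\deg(\Psi,Z)\neq0 .
\]
Consequently, $\Theta_\eps$ has a zero in any given neighbourhood of $\widehat Z$, for all sufficiently small $\eps$. For the resulting soliton, $\dot F$ at $\xi=0$ is as close as we like to a value of $(1-\beta_*)\dot\tau$ on $Z$. So $F$ is not constant, and the metric is not Einstein.

It remains to distinguish the solitons. By \eqref{eq:soliton}, they all have average scalar curvature $n$, so a homothety between two of them is an isometry. An isometry preserves $F$ up to a constant. Hence it maps some principal orbit, namely a component of a regular level set of $F$, onto a principal orbit. The singular orbits are the sets of farthest points on the two sides of a principal orbit, and they have different dimensions. So the isometry preserves the singular orbit $S^{d+3}$, whose scalar curvature is
\[
d+\chi Y(0)-3\eps\chi^2\delta+6/\delta=d+6/\delta+O(1).
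\]
As $Y(0)=2\alpha a$, the bound on the last term does not depend on $j$. By proposition \ref{prop:degree}, we can choose $k$ indices $j$ for which the ranges of $6/\delta$ on $Z_j$ are as far apart as we like. For all large $p$, the corresponding $k$ solitons exist and are pairwise non-homothetic.
\end{proof}

\section{Remarks on the dimension}\label{sec:remarks}
The construction needs $q\geq2$, so that $S^3\times S^q$ carries an Einstein product metric, and $q\leq5$, so that the roots of \eqref{eq:ind} are not real. This leaves exactly one value of $q$ for each residue of $n$ modulo $4$.

The root $\beta=1$ of \eqref{eq:cubic} corresponds to $F=0$ in the limit. When $n$ is divisible by $4$, it coincides with $\beta_*$ on the cone. This is why that case requires the second part of the proof of lemma \ref{lem:beta}.

Finally, the argument relies on compactness and gives no explicit value of $n_0$. It leaves the question open for spheres of small dimension, including $S^4$.

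\end{document}
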